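# Mass, isoperimetry, and stable constant mean curvature hypersurfaces in asymptotically flat manifolds of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study asymptotically flat manifolds of any dimension $n\ge3$ and any decay rate $\tau>(n-2)/2$, with no sign condition on the scalar curvature $R$. We prove that Huisken's isoperimetric mass equals $\max\{m,0\}$, where $m$ is the ADM mass. If $m>0$, large isoperimetric regions are smooth and asymptotic to centered balls. If moreover $\limsup|x|^nR<2n(n-1)m$, they are unique, and their boundaries are the only stable constant mean curvature hypersurfaces that enclose a large compact set. The constant $2n(n-1)$ is sharp.

## 1. Introduction

Let $n\ge3$, $d=n-1$ and $\omega=|\mathbb S^d|$. Throughout, $(M^n,g)$ is smooth, connected and complete, with compact and possibly empty boundary. It is *asymptotically flat*: the complement of a compact set is identified with $\{x\in\mathbb R^n:|x|>1\}$, where $g=\delta+\sigma$ and
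$$|\sigma|+|x||\partial\sigma|+|x|^2|\partial^2\sigma|=O(|x|^{-\tau}),\qquad \tau>\tfrac{n-2}2,\qquad R\in L^1 .$$
The ADM mass is
$$m=\frac1{2d\omega}\lim_{\rho\to\infty}\int_{|x|=\rho}(\partial_i\sigma_{ij}-\partial_j\sigma_{ii})\frac{x_j}{|x|}.$$

Put $M_\rho=M\setminus\{|x|\ge\rho\}$. Let $P$ denote perimeter in the interior of $M$, and let $A(V)=\inf\{P(\Omega):\operatorname{vol}\Omega=V\}$. Minimizers are called *isoperimetric regions*. Define $r_V$ by $V=\omega r_V^n/n$, so that $A_0(V)=\omega r_V^d$ is the Euclidean profile.

Huisken's isoperimetric mass [H, JL] is
$$m_{\rm iso}=\sup_{\{\Omega_j\}}\limsup_{j\to\infty}\frac{2(r_j^n-s_j^n)}{n\,s_j^2},\qquad \operatorname{vol}\Omega_j=\frac\omega n r_j^n,\quad P(\Omega_j)=\omega s_j^d,$$
where the supremum is over exhaustions of $M$ by bounded regions.

A closed embedded hypersurface $\Sigma$ *encloses* $M_\rho$ if, together with $\partial M$, it bounds a bounded region containing $M_\rho$. It is *stable CMC* if its outward mean curvature $H$ is constant and
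$$\int_\Sigma|\nabla f|^2\ge\int_\Sigma(|h_g|^2+\operatorname{Ric}(\nu_g,\nu_g))f^2\quad\text{whenever}\quad\int_\Sigma f=0 .$$
We do not assume that $\Sigma$ is connected or a sphere.

### Results

**Theorem 1.** *As $V\to\infty$, with $r=r_V$,*
$$A(V)=\omega r^d-\tfrac{d\omega}2\max\{m,0\}\,r+o(r),\tag{1.1}$$
*and $m_{\rm iso}=\max\{m,0\}$. More precisely, for every $\Omega$ of volume $V$ there is $\xi\in\mathbb R^n$ with*
$$P(\Omega)\ge\omega r^d-\tfrac{d\omega}2\,m\,(1-|\xi|^2)_+\,r+c_n\frac{|\Omega\,\triangle\,B_r(r\xi)|^2}{r^{n+1}}-o(r).\tag{1.2}$$
*Here $c_n>0$, the symmetric difference is measured in the chart, and the error is uniform in $\Omega$.*

**Theorem 2.** *Let $m>0$. For all large $V$, isoperimetric regions of volume $V$ exist. Each is bounded by $\partial M$ and a single smooth sphere $\Sigma$, and $r_V^{-1}\Sigma\to\mathbb S^d$ in $C^2$ as $V\to\infty$. If in addition*
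$$\limsup_{|x|\to\infty}|x|^nR(x)<2n(n-1)\,m,\tag{$*$}$$
*then for each large $V$ the isoperimetric region $\Omega_V$ is unique.*

**Theorem 3.** *Let $m\ne0$. If $\Sigma_k$ are stable CMC hypersurfaces enclosing $M_{\rho_k}$, with $\rho_k\to\infty$, then $(H_k/d)\,\Sigma_k\to\mathbb S^d$ in $C^2$.*

*If $m>0$ and $(*)$ holds, there is $\rho_0$ such that every stable CMC hypersurface enclosing $M_{\rho_0}$ equals $\partial\Omega_V\setminus\partial M$, where $V$ is the volume it encloses.*

Eichmair and Koerber [EK1] constructed the canonical foliation by stable CMC spheres in all dimensions, assuming $m>0$, decay of three derivatives, and $R=o(|x|^{-n})$. By Theorem 3, its far-out leaves are the unique isoperimetric hypersurfaces for their volumes. They are also the only stable CMC hypersurfaces enclosing $M_{\rho_0}$. The enclosure hypothesis cannot be dropped, because $M$ may contain a Euclidean half-space [CS].

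**Theorem 4.** *For each $n\ge3$ there is a metric on $\mathbb R^n$ that is asymptotically flat, with all derivatives, at every rate $\tau<n-2$, has no closed minimal hypersurfaces, and satisfies*
$$m>0,\qquad 0\le|x|^nR\le2n(n-1)m .$$
*For a sequence $V_j\to\infty$ it has infinitely many isoperimetric regions of volume $V_j$.*

### Previous results and what is new

*Isoperimetric mass.* Centered coordinate balls recover the ADM mass, by work of Fan, Shi and Tam [FST] and Miao; see [GH] for general $n$. The opposite bound, over all regions, was proposed by Huisken. For $n=3$ and $R\ge0$ it was proved by Jauregui and Lee [JL] and by Chodosh, Eichmair, Shi and Yu [CESY]. Benatti, Fogagnolo and Mazzieri [BFM] proved it under asymptotics weaker than ours. These proofs rest on the monotonicity of the Hawking mass, which is three-dimensional. The higher-dimensional problem is listed as open in [BF]. Jauregui, Lee and Unger [JLU] observed that $m_{\rm iso}\ge0$ always holds. Theorem 1 determines $m_{\rm iso}$ in every dimension, with no curvature sign.

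*Isoperimetric regions.* Building on Bray's thesis, Eichmair and Metzger [EM] proved uniqueness in all dimensions for metrics asymptotic to Schwarzschild. For general asymptotics, existence is in [CCE]. Centering was known only for $n=3$: see [CESY] for $R\ge0$ and Yu [Y] for $R=O(|x|^{-5/2-\tau})$. For $n\ge4$, the best result I know is [EK2]. It assumes $n\le7$, $\tau>n-3$ and $R\geq0$, and shows that a large isoperimetric region either contains or avoids a given compact set. Theorem 2 covers all $n$ and all $\tau>(n-2)/2$.

*Stable CMC hypersurfaces.* The uniqueness problem goes back to Huisken and Yau [HY] and Qing and Tian [QT]. For $n=3$, Nerz [N] proved uniqueness under a centering assumption, and Ma [Ma] proved global uniqueness for $\tau=1$. Eichmair and Koerber [EK1] proved global uniqueness for $n=3$, $\tau>1/2$ and $0\le R=o(|x|^{-3})$. When $R$ changes sign they need a pinching condition between the inner radius and the area radius. For $4\le n\le7$ they obtain local uniqueness. Theorem 3 is global in every dimension, and for $n=3$ it removes the pinching condition.

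*The role of $(*)$.* Theorem 4 shows that nonnegativity and integrability of $R$ do not suffice for uniqueness, even when $n=3$. Thus the uniqueness assertion of [CESY, Theorem 1.1], repeated in [Y], needs an additional hypothesis such as $(*)$. Those papers quote local uniqueness from the literature on the canonical foliation. Their centering conclusion is correct, as Theorem 2 confirms.

### Method

We use neither geometric flows nor the positive mass theorem. For Theorem 1 we add an antisymmetric term to the linearized area integrand, so that its divergence is controlled by the scalar curvature alone. The Fusco–Julin inequality then reduces arbitrary sets to balls. For Theorem 3 we use an exact flux identity. Its error is controlled by one scale-invariant $W^{2,2d/n}$ estimate, which works precisely when $\tau>(n-2)/2$. The use of flux integrals, and the integrations by parts below, have their origin in [HY, QT, FST, CE, EK1].

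## 2. Preliminaries

Unless marked otherwise, norms, integrals, the outward normal $\nu$ and the second fundamental form $h$ are Euclidean. Decreasing $\tau$, we assume
$$d-1<2\tau<d .$$

Multiply $\sigma$ by $\chi(|x|/\lambda)$, where $\chi$ is a smooth cutoff with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The large constant $\lambda$ is fixed in Section 3. We keep the name $\sigma$. Then $\hat g=\delta+\sigma$ is a metric on $\mathbb R^n$ that equals $g$ for $|x|\ge2\lambda$. For $j\le2$ we have $|\partial^j\sigma|\le C(\lambda+|x|)^{-\tau-j}$, with $C$ independent of $\lambda$. Set
$$T=(\operatorname{tr}\sigma)\delta-\sigma,\qquad U=\operatorname{div}T,\qquad S=-\operatorname{div}U .$$
Then $\operatorname{tr}T=d\operatorname{tr}\sigma$. The $\hat g$-area element of a hypersurface is $1+\frac12T(\nu,\nu)+O(|\sigma|^2)$ times the Euclidean one. The function $S$ is the linearized scalar curvature, so
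$$S=R+O(|x|^{-2-2\tau})\ \text{ at infinity},\qquad S\in L^1(\mathbb R^n),\qquad\int_{\mathbb R^n}S=2d\omega m.\tag{2.1}$$
When rescaling by $y=x/r$ we write $\sigma_r(y)=\sigma(ry)$ and $S_r(y)=r^2S(ry)$.

We use two known results.

**Fusco–Julin inequality** [FJ]. Let $E\subset\mathbb R^n$ have measure $\omega r^n/n$ and perimeter $\omega r^d+D$. Then there is $a\in\mathbb R^n$ with
$$\int_{\partial^*E}\Big|\nu-\frac{x-a}{|x-a|}\Big|^2+\frac{|E\triangle B_r(a)|^2}{r^{n+1}}\le C_nD.\tag{2.2}$$

**Allard's theorem** (see [S]), combined with the monotonicity formula and Schauder estimates. Let $g_k\to\delta$ in $C^2_{\rm loc}$ on an open set. Let $\Sigma_k$ be properly embedded hypersurfaces with uniformly bounded constant $g_k$-mean curvature. Suppose that their area measures converge to that of a smooth hypersurface, with multiplicity one. Then they converge locally as single $C^{2,\alpha}$ graphs.

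**Radial graphs.** Let $E=\{\xi+s\theta:\theta\in\mathbb S^d,\ 0\le s<1+u(\theta)\}$, with $\|u\|_{C^1}$ small. We always take $\xi$ to be the Euclidean barycenter of $E$, so that
$$\int_{\mathbb S^d}(1+u)^{n+1}\theta=0.\tag{2.3}$$
The mean curvature of $\partial E$ in the metric $\delta+\sigma_r$ is
$$H=d-(\Delta+d)u+\mathcal N+\mathcal E.\tag{2.4}$$
Here $\mathcal N=\mathbf a(u,\nabla u)\cdot\nabla^2u+\mathbf b(u,\nabla u)$, where $\mathbf a$ and $\mathbf b$ are smooth and vanish at the origin to first and second order respectively. The term $\mathcal E$ is a linear combination of the components of $\sigma_r$, $\partial\sigma_r$ and $\sigma_r\otimes\nabla^2u$, with coefficients smooth in $(\theta,u,\nabla u,\sigma_r)$. The metric terms are evaluated at $\xi+(1+u)\theta$.

The kernel of $\Delta+d$ is spanned by the coordinate functions. Hence, for $1<p<\infty$,
$$\|u\|_{W^{2,p}}\le C\Big(\|(\Delta+d)u\|_{L^p}+\Big|\int u\,\theta\Big|\Big).\tag{2.5}$$
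Integrating $(\Delta+d)u+c$ to estimate a constant $c$, we also get
$$\|u\|_{W^{2,p}}+|c|\le C\Big(\|(\Delta+d)u+c\|_{L^p}+\Big|\int u\Big|+\Big|\int u\,\theta\Big|\Big).\tag{2.6}$$

## 3. The sharp isoperimetric inequality

We repeatedly use the rearrangement bound
$$\int_F|x-b|^{-q}\,dx\le C|F|^{1-q/n}\qquad(0<q<n,\ b\in\mathbb R^n).\tag{3.1}$$

**Lemma 5.** *There is a $C^1$ matrix field $Q$ with symmetric part $T$ such that $|Q|\le C(\lambda+|x|)^{-\tau}$, with $C$ independent of $\lambda$. The field $G_j=\partial_iQ_{ij}$ satisfies, for every measurable $F$,*
$$\int_F|G|\le C\|S\|_{L^1}|F|^{1/n}.$$

*Proof.* Let $K=x/(\omega|x|^n)$, whose divergence is the Dirac mass. Put
$$Q_{ij}=T_{ij}-K_i*U_j+K_j*U_i .$$
We have $|U|\le C(\lambda+|x|)^{-1-\tau}$ and $1<1+\tau<n$. So the convolutions are bounded by $C(\lambda+|x|)^{-\tau}$, and $C$ is independent of $\lambda$ by scaling. Derivatives may be placed on $U$, which gives $G_j=U_j-U_j-K_j*S$. Now apply Fubini's theorem and (3.1). ∎

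**Proposition 6.** *If $\lambda$ is large enough, there is $\gamma<1$ with the following property. For $E,r,D,a$ as in (2.2), with $r\geq1$,*
$$\Big|P_{\hat g}(E)-A_0(\operatorname{vol}_{\hat g}E)-D+\frac1{4r}\int_{B_r(a)}(r^2-|x-a|^2)\,S\Big|\le\frac D2+Cr^\gamma .$$

*Proof.* Write $B=B_r(a)$, $t=|x-a|$ and $e=(x-a)/t$. Let $w=C_0(\lambda+|x|)^{-\tau}$ bound both $|\sigma|$ and $|Q|$. Constants are independent of $\lambda$ unless indicated. The vector fields below are bounded and have divergence integrable on $E$. The divergence theorem therefore applies to them, by cutting off near $a$ and near infinity.

*Step 1: consequences of (2.2).* Since $\operatorname{div}e=d/t$ and $|E|=|B|$,
$$d\int_{E\triangle B}\Big|\frac1t-\frac1r\Big|=\int_B\frac dt-\int_E\frac dt=\frac12\int_{\partial^*E}|\nu-e|^2-D\le CD.\tag{3.2}$$
Next, $1=e\cdot\nu+\frac12|\nu-e|^2$, and $|\operatorname{div}(w^2e)|\le C(|x|^{-1-2\tau}+t^{-1-2\tau})$. As $1+2\tau<n$, (3.1) gives
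$$\int_{\partial^*E}w^2\le Cr^{d-2\tau}+C(\sup w)^2D.\tag{3.3}$$

*Step 2: linearization.* Define
$$L(E)=\frac12\int_{\partial^*E}T(\nu,\nu)-\frac d{2r}\int_E\operatorname{tr}\sigma .$$
By (3.1), $\int_Ew^j\le Cr^{n-j\tau}$ for $j=1,2$. Also $A_0'(|E|)=d/r$, and $A_0''=O(r^{-n-1})$ at comparable volumes. Taylor expansion gives
$$\big|P_{\hat g}(E)-A_0(\operatorname{vol}_{\hat g}E)-D-L(E)\big|\le C\int_{\partial^*E}w^2+Cr^{d-2\tau}.\tag{3.4}$$

*Step 3: the ball.* The field with components $T_{ij}(x-a)_j$ has divergence $U\cdot(x-a)+d\operatorname{tr}\sigma$. Integrating by parts twice,
$$2rL(B)=\int_BU\cdot(x-a)=-\frac12\int_B(r^2-t^2)S.\tag{3.5}$$

*Step 4: comparison of $E$ with $B$.* Let $Y_i=Q_{ij}e_j$. The antisymmetric part of $Q$ does not contribute to $Q_{ij}\nu_i\nu_j$. Hence $T(\nu,\nu)=Y\cdot\nu+O(w|\nu-e|)$ on $\partial^*E$, and $T(\nu,\nu)=Y\cdot\nu$ on $\partial B$. Moreover $|\operatorname{div}Y|\le|G|+Cw/t$. Therefore
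$$|L(E)-L(B)|\le C\int_{\partial^*E}w|\nu-e|+\int_{E\triangle B}|G|+C\int_{E\triangle B}w\Big(\frac1t+\frac1r\Big).\tag{3.6}$$
Let $\eta\in(0,1)$ and suppose that $\sup w\le\eta/2$.

By (2.2), the first term in (3.6) is at most $\eta D+C_\eta\int_{\partial^*E}w^2$.

By Lemma 5, (2.2) and Young's inequality, the second term is at most
$$C_\lambda(r^{n+1}D)^{1/(2n)}\le\eta D+C_{\eta,\lambda}\,r^{(n+1)/(2n-1)} .$$

For the third term let $Z=\{x:\eta|t-r|<w\,(t+r)\}$. Outside $Z$ the integrand is at most $\eta|1/t-1/r|$, which contributes at most $C\eta D$ by (3.2). On $Z$ we have $r/3<t<3r$ and $|t-r|<4rw/\eta$. A sphere of radius $t$ meets a ball of radius $2s$ in area at most $C\min\{s,t\}^d$. So the part of $Z$ where $s\le\lambda+|x|<2s$ has measure at most $C_\eta\, rs^{-\tau}\min\{s,r\}^d$. Summing over dyadic $s$ and using $0<2\tau<d$,
$$\int_Zw\Big(\frac1t+\frac1r\Big)\le C_\eta\sum_{s=2^j}s^{-2\tau}\min\{s,r\}^d\le C_\eta r^{d-2\tau}.$$

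Combining (3.3)–(3.6), the total error is at most
$$\big(C\eta+C_\eta(\sup w)^2\big)D+C_{\eta,\lambda}r^\gamma,\qquad\gamma=\max\Big\{d-2\tau,\frac{n+1}{2n-1}\Big\}<1 .$$
Choose $\eta$ small, and then $\lambda$ large. ∎

**Proof of Theorem 1.** The function $y\mapsto(1-|y|^2)_+$ is bounded and Lipschitz. By (2.1) and dominated convergence, uniformly in $a$,
$$\frac1{4r}\int_{B_r(a)}(r^2-|x-a|^2)S=\frac{d\omega}2\,m\,\Big(1-\frac{|a|^2}{r^2}\Big)_+r+o(r).\tag{3.7}$$

Given $\Omega$ of volume $V$ and finite perimeter, put $E=\Omega\cap\{|x|>2\lambda\}$. Then $P_{\hat g}(E)\le P(\Omega)+C$ and $\operatorname{vol}_{\hat g}E=V+O(1)$. Proposition 6, (3.7) and (2.2) give (1.2), except that the mass and asymmetry terms involve the Euclidean volume radius of $E$ instead of $r_V$. The two radii differ by $O(r^{1-\tau})$. After decreasing $c_n$, exchanging them costs $O(r^{1-\tau}+r^{d-2\tau})=o(r)$.

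Inequality (1.2) gives the lower bound in (1.1). For the upper bound, apply Proposition 6 to balls, for which $D=0$. Take $a=0$ if $m\ge0$, and $|a|=3r$ if $m<0$.

The quotient defining $m_{\rm iso}$ is decreasing in $s_j$, so (1.1) gives $m_{\rm iso}\le\max\{m,0\}$. The exhaustion by the sets $M_\rho$ gives $m_{\rm iso}\ge m$. Finally, as in [JLU], the exhaustion $M_{\rho_j}\cup B_{t_j}(3t_je_1)$, with $\rho_j^n=o(t_j)$ and $\rho_{j+1}>4t_j$, gives $m_{\rm iso}\ge0$. ∎

## 4. Existence and shape of isoperimetric regions

Here we prove Theorem 2 except for uniqueness. Let $m>0$ and $r=r_V$. Comparing (1.1) and (1.2), every $\Omega$ of volume $V$ with $P(\Omega)\le A(V)+1$ has $\xi=o(1)$ and
$$\operatorname{vol}(\Omega\triangle M_r)=o(r^n),\tag{4.1}$$
uniformly as $V\to\infty$.

**Adjusting volume.** There are $\eta_0,\Lambda>0$ such that the following holds for large $r$. Suppose that $\operatorname{vol}(F\triangle M_r)\le\eta_0r^n$, $P(F)\le2\omega r^d$ and $|v|\le\eta_0r^n$. Then there is $F'$ with
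$$\operatorname{vol}F'=\operatorname{vol}F+v,\qquad P(F')\le P(F)+\Lambda|v|/r.\tag{4.2}$$
To see this, let $\Phi_s$ be the flow of $X=\varphi(|x|/r)\,x$, where $\varphi\in C_c^\infty(\frac14,4)$ equals $1$ on $[\frac12,2]$. Since $|\nabla^gX|\le C$, for $|s|\le\frac12$ we have $P(\Phi_sF)\le(1+C|s|)P(F)$. If $\eta_0$ is small, we also have
$$\frac d{ds}\operatorname{vol}(\Phi_sF)\ge\frac d{ds}\operatorname{vol}(M_{e^sr})-C\eta_0r^n\ge cr^n .$$
This gives (4.2).

**Existence.** Fix $V$ large. A minimizing sequence $\Omega_j$ subconverges in $L^1_{\rm loc}$ to a set $\Omega$ of volume $V-v$, where $v\ge0$. This set satisfies (4.1), so $v=o(r^n)$.

Choose $\rho_j\to\infty$ so slowly that $\operatorname{vol}((\Omega_j\triangle\Omega)\cap M_{\rho_j+1})\to0$. By the coarea formula we may increase $\rho_j$ by at most $1$ so that the area of $\Omega_j\cap\{|x|=\rho_j\}$ tends to zero. Use lower semicontinuity inside $M_{\rho_j}$ and the Euclidean isoperimetric inequality outside. Together with (4.2), this gives
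$$P(\Omega)+A_0(v)\le A(V)\le P(\Omega)+\Lambda v/r .$$
Since $A_0(v)=c\,v^{d/n}$ and $v=o(r^n)$, we get $v=0$. So $\Omega$ is isoperimetric.

**Shape.** Let $\Omega$ be any isoperimetric region of large volume. By (4.1) and (4.2),
$$P(\Omega)\le P(F)+\frac\Lambda r\operatorname{vol}(F\triangle\Omega)\quad\text{whenever}\quad\operatorname{vol}(F\triangle\Omega)\le\tfrac12\eta_0r^n.\tag{4.3}$$
On $\{|y|>\frac18\}$, the sets $r^{-1}\Omega$ are thus uniformly almost minimizing, for metrics that converge uniformly in $C^2$ to $\delta$. They converge there in $L^1$ to the unit ball.

We apply the standard density estimates and $\varepsilon$-regularity theorem for almost minimizers (see [Mag, Part III]), followed by Schauder estimates. These hold in every dimension. They show that $r^{-1}\partial\Omega\cap\{|y|\ge\frac14\}$ is a single smooth CMC graph converging to $\mathbb S^d$ in $C^2$.

In particular, $\Omega$ is bounded and contains $\{r/4\le|x|\le3r/4\}$. Put $W=M_{r/2}\setminus\Omega$. Taking $F=\Omega\cup W$ in (4.3) gives $P(W)\le\Lambda\operatorname{vol}(W)/r$. A connected asymptotically flat manifold satisfies an isoperimetric inequality $P(W)\ge c\operatorname{vol}(W)^{d/n}$. Since $\operatorname{vol}W=o(r^n)$, the set $W$ is null. This proves the assertions about shape.

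## 5. A flux identity and uniqueness

**Lemma 7.** *Let $E\subset\mathbb R^n$ be bounded and smooth, and suppose that $\Sigma=\partial E$ has constant mean curvature $H$ in the metric $\delta+\sigma$. Let $a\in\mathbb R^n$ and $z=\frac Hd(x-a)$. Then*
$$\int_ES\,z=\int_\Sigma\Big(\mathcal B_1(\partial\sigma,\nu-z)+\mathcal B_2(\sigma,\partial\sigma)+H\,\mathcal B_3(\sigma,\sigma)\Big),\tag{5.1}$$
*where the $\mathcal B_i$ are universal $\mathbb R^n$-valued bilinear maps with coefficients smooth in $(\sigma,\nu)$. The same holds for the rescaled metrics $\delta+\sigma_r$.*

*Proof.* Write $\equiv$ for equality up to terms of the form on the right of (5.1). The derivative of $P_{\hat g}-H\operatorname{vol}_{\hat g}$ under translation of $E$ in the direction $e_l$ vanishes. Expanding the area and volume elements and using $\int_\Sigma\nu_l=0$, we get
$$0\equiv\int_\Sigma\big((\partial_lT)(\nu,\nu)-H\operatorname{tr}\sigma\,\nu_l\big)\equiv\int_\Sigma\big((\partial_lT)(\nu,z)-H\operatorname{tr}\sigma\,\nu_l\big).$$
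Every smooth field $X$ satisfies $\int_\Sigma\partial_lX\cdot\nu=\int_\Sigma(\operatorname{div}X)\nu_l$, as both sides equal $\int_E\partial_l\operatorname{div}X$. Take $X=Tz$, for which $\operatorname{div}X=U\cdot z+H\operatorname{tr}\sigma$. We obtain
$$0\equiv\int_\Sigma\Big((U\cdot z)\nu_l-\frac HdT(e_l,\nu)\Big).$$
Now $(U\cdot z)\nu_l-(U\cdot\nu)z_l=(U\cdot\nu)(\nu-z)_l-(U\cdot(\nu-z))\nu_l$, which is of type $\mathcal B_1$. Hence
$$0\equiv\int_\Sigma\Big(z_lU-\frac HdTe_l\Big)\cdot\nu=\int_Ez_l\operatorname{div}U=-\int_ES\,z_l.\qquad∎$$

**Proposition 8.** *Assume $m>0$ and $(*)$. Let $\Sigma_k^0$ and $\Sigma_k^1$ be CMC hypersurfaces enclosing the same volume $V_k\to\infty$, with $r_{V_k}^{-1}\Sigma^i_k\to\mathbb S^d$ in $C^2$. Then $\Sigma^0_k=\Sigma^1_k$ for large $k$.*

*Proof.* Drop $k$, rescale by $r=r_V$, and put $\varepsilon=r^{-\tau}$. Then $\varepsilon^2=o(r^{2-n})$, and $\|\sigma_r\|_{C^2}\le C\varepsilon$ on $\{\frac12\le|y|\le2\}$. The rescaled hypersurfaces bound regions $E_i\subset\mathbb R^n$ and have mean curvatures $H_i$. They are radial graphs of functions $u_i$ about the barycenters $\xi_i$, with $\xi_i\to0$ and $u_i\to0$ in $C^2$. Let $\|\cdot\|$ be the norm of $W^{2,n}(\mathbb S^d)\subset C^1(\mathbb S^d)$.

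The volume constraint gives $|E_i|=\omega/n+O(\varepsilon)$. With (2.3), this yields $|\int u_i|+|\int u_i\theta|\le C\varepsilon+o(1)\|u_i\|$. By (2.4) and (2.6),
$$\|u_i\|+|H_i-d|\le C\varepsilon.\tag{5.2}$$

Put $\zeta=\xi_1-\xi_0$ and $v=u_1-u_0$. Subtracting the two equations (2.4) gives
$$\|(\Delta+d)v+H_1-H_0\|_{L^n}\le C\varepsilon(|\zeta|+\|v\|).$$
Equality of the enclosed volumes gives $\big||E_1|-|E_0|\big|\le C\varepsilon|E_0\triangle E_1|$. With (2.3) and (5.2), this bounds $|\int v|+|\int v\theta|$ by $C\varepsilon(|\zeta|+\|v\|)$ as well. By (2.6),
$$\|v\|+|H_1-H_0|\le C\varepsilon|\zeta|.\tag{5.3}$$
It remains to show that $\zeta=0$.

For $s\in[0,1]$, let $E_s$ be bounded by the radial graph of $u_s=u_0+sv$ about $\xi_s=\xi_0+s\zeta$. Put
$$I_s=\int_{E_s}S_r(y)\,(y-\xi_s)\,dy .$$
Apply Lemma 7 to $E_i$ with $a=\xi_i$, and pull the right side back to $\mathbb S^d$. By (5.2) and (5.3), each of $\sigma_r$, $\partial\sigma_r$ and $\nu-z$ is $O(\varepsilon)$, and changes by $O(\varepsilon|\zeta|)$ between $i=0$ and $i=1$. The normal, the area element and $H$ also change by $O(\varepsilon|\zeta|)$. By bilinearity,
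$$|I_1-I_0|\le C\varepsilon^2|\zeta|.\tag{5.4}$$

On the other hand, $\partial E_s$ moves with normal speed $(\zeta+v\theta)\cdot\nu=\zeta\cdot\theta+O(\varepsilon|\zeta|)$, and $|S_r|\le C\varepsilon$ on $\partial E_s$. Hence
$$\frac d{ds}I_s\cdot\zeta=-|\zeta|^2\int_{E_s}S_r+\int_{\mathbb S^d}S_r\big(\xi_s+(1+u_s)\theta\big)(\zeta\cdot\theta)^2\,d\theta+O(\varepsilon^2|\zeta|^2).$$
By $(*)$, there is $\kappa\in(0,2ndm)$ with $|x|^nR\le\kappa$ near infinity. By (2.1),
$$\int_{E_s}S_r=r^{2-n}(2d\omega m+o(1)),\qquad S_r\le r^{2-n}(\kappa+o(1))\ \text{ on }\partial E_s .$$
Since $\int_{\mathbb S^d}(\zeta\cdot\theta)^2=\omega|\zeta|^2/n$, integration in $s$ gives
$$(I_1-I_0)\cdot\zeta\le-\frac\omega n\big(2ndm-\kappa-o(1)\big)\,r^{2-n}|\zeta|^2 .$$
Together with (5.4) and $\varepsilon^2=o(r^{2-n})$, this forces $\zeta=0$. Then $v=0$ by (5.3). ∎

Section 4 and Proposition 8 prove **Theorem 2**.

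## 6. Stable CMC hypersurfaces

We now prove Theorem 3. We drop the index $k$ where possible and pass to subsequences freely. View $\Sigma$ as $\partial E$ in $(\mathbb R^n,\hat g)$. Then $E\supset B_\rho(0)$, where $\rho=\min_\Sigma|x|\to\infty$.

Compare $\Sigma$ with centered coordinate spheres at its nearest and farthest points. This gives $0<H\le(d+o(1))/\rho$. Put $r=d/H$, so that $r\to\infty$. The same comparison at the farthest point of a component shows:
$$\text{every component of }\Sigma\text{ contains a point with }|x|\ge(1-o(1))\,r.\tag{6.1}$$

### Step 1. Monotonicity about the origin

Let $F(s)$ be the $g$-area of $\Sigma\cap B_s(0)$. Let $\Theta(s)$ be $F(s)$ divided by the volume of a Euclidean $d$-ball of radius $s$. The field $X=x$ has $\operatorname{div}^g_\Sigma X=d+O(|x|^{-\tau})$. The first variation and coarea formulas give, for almost every $s\geq\rho$,
$$d\cdot F(s)\le(1+Cs^{-\tau})\,sF'(s)+C\frac srF(s)+C\int_{\Sigma\cap B_s}|x|^{-\tau}.$$
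Fix $t$ and let $\Theta^*=\sup_{s\le t}\Theta(s)$. For $s\le t$ the last integral is at most $C\Theta^*s^{d-\tau}$. Hence $\Theta'\ge-C(s^{-1-\tau}+r^{-1})\Theta^*$ almost everywhere on $[\rho,t]$. Since $F$ is nondecreasing, we may integrate this inequality. Absorbing $\Theta^*$, we find $c>0$ such that
$$\Theta(s)\le\big(1+C\rho^{-\tau}+Ct/r\big)\,\Theta(t)\qquad\text{for }s\le t\le cr.\tag{6.2}$$

In particular, $F(s)\le C(s/r)^2F(r)$ for $s\le r$. A dyadic sum then gives $\int_{\Sigma\cap B_r}|x|^{-2-\tau}\le C\rho^{-\tau}r^{-2}F(r)$.

Let $a\in\mathbb R^n$ and $z=(x-a)/r$. On $B_r(0)$ the function $1+|z|$ varies by a factor of at most $3$. On $\Sigma\setminus B_r(0)$ we have $|x|^{-2-\tau}\le\rho^{-\tau}r^{-2}$. Therefore
$$r^2\int_\Sigma|x|^{-2-\tau}(1+|z|)^2\le C\rho^{-\tau}\int_\Sigma(1+|z|)^2.\tag{6.3}$$

### Step 2. $\Sigma$ is close to one round sphere

We use coordinate test functions, as in Reilly's eigenvalue estimate [R]. Let $\langle\cdot\rangle$ denote the average over $\Sigma$ with respect to $g$-area, and choose $a$ so that $\langle z\rangle=0$.

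Insert the components of $z$ in the stability inequality and sum. We have
$$\sum_i|\nabla z_i|_g^2=\frac{d+o(1)}{r^2},\qquad |h_g|^2\ge\frac d{r^2},\qquad|\operatorname{Ric}|\le C|x|^{-2-\tau}.$$
With (6.3), this gives $\langle|z|^2\rangle\le1+o(1)$.

Next apply the first variation formula to the field $x-a$. Its tangential divergence is $d+O(r|z||x|^{-1-\tau})$. The error has average $o(1)$, by Cauchy–Schwarz and (6.3). Since $Hr=d$, we get $\langle z\cdot\nu\rangle\to1$. Consequently
$$\langle|z-\nu|^2\rangle\to0.\tag{6.4}$$

Let $\tilde E=(E-a)/r$ and $\tilde\Sigma=\partial\tilde E$. The field $Y(z)=z/\max\{1,|z|\}^n$ is Lipschitz, fixes unit vectors, and has divergence $n\mathbf 1_{B_1}$. In particular $|Y(z)-\nu|\le C|z-\nu|$. By (6.4) and the divergence theorem for the fields $z$ and $Y$,
$$n|\tilde E|=(1+o(1))|\tilde\Sigma|,\qquad n|\tilde E\cap B_1|=(1+o(1))|\tilde\Sigma| .$$
The second relation gives $|\tilde\Sigma|\le\omega+o(1)$. The first, with the Euclidean isoperimetric inequality, gives $|\tilde\Sigma|\ge\omega-o(1)$. So $\tilde E\to B_1$ in $L^1$ and $|\tilde\Sigma|\to\omega$. Hence the area measure of $\tilde\Sigma$ converges to that of $\mathbb S^d$, with no loss of mass.

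Fix $\eta>0$. After rescaling by $r$, the metrics converge uniformly in $C^2$ outside $B_{\eta r}(0)$. The lower area bound from the monotonicity formula, and Allard's theorem, give
$$\sup_{\Sigma\setminus B_{\eta r}(0)}|\nu-z|\to0,\qquad\sup_{\Sigma\setminus B_{\eta r}(0)}r|h|=O(1).\tag{6.5}$$

Suppose that $|a|\ge(1+3\eta)r$ along a subsequence, with $\eta<\frac14$. By (6.5), $\Sigma$ misses $\{\eta r\le|x|\le2\eta r\}$. By (6.1), it then misses $B_{2\eta r}(0)$. So $E\subset B_{(1+o(1))r}(a)$, contradicting $0\in E$.

We may therefore assume that $a/r\to\xi$ with $|\xi|\le1$, and that $\Sigma\subset B_{3r}(0)$. Use (6.2) with $t=\eta r$, and let $\eta\to0$. This gives
$$\sup_s\Theta(s)\le C,\qquad\limsup_k\Theta(s_k)\le1\ \text{ whenever }s_k=o(r).\tag{6.6}$$
We must show that $\xi=0$. The difficult case is $|\xi|=1$, where $\rho/r$ may tend to zero arbitrarily fast.

### Step 3. Curvature decay

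**Claim A.** *Let $x_k\in\Sigma_k$ with $s_k=|x_k|=o(r)$. Then a subsequence of $s_k^{-1}\Sigma_k$ converges in $C^{2,\alpha}_{\rm loc}(\mathbb R^n\setminus\{0\})$, with multiplicity one, to an affine hyperplane $\Pi$.*

By (6.6) there is a varifold limit whose area ratios about $0$ are at most $1$. It is stationary away from $0$. A cutoff argument, using the area bound and $d\ge2$, shows that it is stationary across $0$. By monotonicity it has density at least $1$ on its support away from $0$, and this support contains $y_0=\lim x_k/s_k$. Its area ratios about $y_0$ are therefore identically $1$. So it is a hyperplane of multiplicity one, and Allard's theorem proves the claim.

By Claim A and (6.5), $|x||h|\le C$ on $\Sigma$.

**Claim B.** *On $\Sigma$ we have $|x||h|\le C\phi(|x|)$, where $\phi(s)=s^{-1/2}+(s/r)^{1/2}$.*

Suppose not. Let $x_k$ maximize $|x||h|/\phi(|x|)$ on $\Sigma_k$, so that the maxima tend to infinity. Put $s_k=|x_k|$ and $\varepsilon_k=s_k|h(x_k)|$. Then $\phi(s_k)=o(\varepsilon_k)$. As $\varepsilon_k$ is bounded, $s_k=o(r)$. Thus Claim A applies, and $\varepsilon_k\to0$.

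By the choice of $x_k$, the second fundamental form of $s_k^{-1}\Sigma_k$ satisfies
$$|h_k(y)|\le\varepsilon_k\max\{|y|^{-3/2},|y|^{-1/2}\},\qquad|h_k(y_k)|=\varepsilon_k\ \text{ at }y_k=x_k/s_k.\tag{6.7}$$
Its Euclidean mean curvature is $O(s_k/r+s_k^{-\tau})$ in $C^\alpha_{\rm loc}(\mathbb R^n\setminus\{0\})$. This is $o(\varepsilon_k)$, because $\tau>\frac12$.

Regard $N_k=(\nu_k-\nu_k(y_k))/\varepsilon_k$ as a map on compact subsets of the connected set $\Pi\setminus\{0\}$. By (6.7), a subsequence converges locally uniformly, and weakly-$*$ in $W^{1,\infty}_{\rm loc}$, to a field $N$. This field is tangent to $\Pi$, because $N_k\cdot\nu_k(y_k)=-\frac12\varepsilon_k|N_k|^2\to0$. Its derivative $DN$ is the weak limit of $h_k/\varepsilon_k$. So $DN$ is symmetric and trace-free, and
$$|DN|\le\max\{|y|^{-3/2},|y|^{-1/2}\}.$$

Near $y_k$, write the hypersurface as the graph of a function $f_k$ over its tangent plane. By (6.7), $f_k/\varepsilon_k$ is bounded in $C^2$. Schauder estimates for the mean curvature equation bound it in $C^{2,\alpha}$ on a smaller disc. Hence $|DN(y_0)|=1$.

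If $0\in\Pi$, then $|N|\le C|y|^{-1/2}$ near $0$. As $d\ge2$, in all cases $N\in W^{1,1}_{\rm loc}(\Pi)$. Thus $N$ is divergence-free and curl-free on all of $\Pi$, and so it is harmonic. Then $DN$ is harmonic and tends to zero at infinity, so $DN=0$. This contradiction proves Claim B.

### Step 4. $\Sigma$ is a $C^1$-small radial graph

By Claim A, there is $\eta_1>0$ such that the following holds for large $k$. Every $x\in\Sigma$ with $|x|\le\eta_1r$ can be joined to a point of norm $2|x|$ by a path in $\Sigma\setminus B_{|x|/2}(0)$ of length at most $3|x|$.

Let $\eta\le\eta_1$ and $|x|\le\eta r$. Concatenate such paths until reaching a point $x'$ with $\eta r<|x'|\le2\eta r$. Summing Claim B over the dyadic scales traversed gives
$$|\nu(x)-\nu(x')|\le C(\rho^{-1/2}+\eta^{1/2}),\qquad|z(x)-z(x')|\le3\eta .$$
Apply (6.5) at $x'$. Letting $k\to\infty$ and then $\eta\to0$, we conclude that $\sup_\Sigma|\nu-z|\to0$.

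Now replace $a$ by the Euclidean barycenter of $E$. By Step 2 this changes $a$ by $o(r)$, so the last conclusion persists. Radial projection from $a$ is then a covering $\Sigma\to\mathbb S^d$. It has one sheet, because $|\Sigma|=(\omega+o(1))r^d$. So $r^{-1}\Sigma$ is the radial graph about $a/r$ of a function $u$ that satisfies (2.3) and $\|u\|_{C^1}\to0$.

### Step 5. Centering

On $r^{-1}\Sigma$ we have $H=d$ and $\rho/r\le|y|\le3$. Put $\beta(y)=r^{-\tau}|y|^{-1-\tau}$. On this hypersurface,
$$|\partial\sigma_r|\le C\beta,\qquad|\sigma_r|\le C|y|\beta,\qquad\sup|\sigma_r|\to0 .$$
By (2.4),
$$|(\Delta+d)u|\le o(1)\big(|u|+|\nabla u|+|\nabla^2u|\big)+C\beta .$$

Take $p=2d/n\in(1,d)$. Its Hölder conjugate $p'=2d/(d-1)$ is also its Sobolev exponent on $\mathbb S^d$. By (2.3), (2.5) and the Sobolev inequality,
$$\|\nu-z\|_{L^{p'}}\le C\|u\|_{W^{1,p'}}\le C\|u\|_{W^{2,p}}\le C\|\beta\|_{L^p}.$$
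Lemma 7 for the rescaled metric now gives
$$r^{2-n}\Big|\int_ES\,z\,dx\Big|\le C\|\beta\|_{L^p}^2+C\int_{r^{-1}\Sigma}|y|\beta^2.\tag{6.8}$$

By (6.6), $\int_{r^{-1}\Sigma}|y|^{-q}\le C(\rho/r)^{d-q}$ for $q>d$. Both $q=p(1+\tau)$ and $q=1+2\tau$ exceed $d$, precisely because $\tau>(n-2)/2$. Each term on the right of (6.8) is therefore at most
$$Cr^{-2\tau}(\rho/r)^{n-2-2\tau}=Cr^{2-n}\rho^{n-2-2\tau}.$$
Thus
$$\Big|\int_ES\,\frac{x-a}r\,dx\Big|\le C\rho^{n-2-2\tau}\to0 .$$

The integrand is bounded by $2|S|$, and the sets $E$ exhaust $\mathbb R^n$. By dominated convergence and (2.1), the integral tends to $-2d\omega m\,\xi$. Since $m\ne0$, we get $\xi=0$.

By Step 4, $r^{-1}\Sigma$ now stays away from the origin. By Allard's theorem it converges to $\mathbb S^d$ in $C^2$. Every subsequence has a further subsequence with this limit, which proves the first assertion of Theorem 3.

For the second assertion, suppose that $\Sigma_k$ are counterexamples with $\rho_k\to\infty$. Their enclosed volumes $V_k$ satisfy $r_{V_k}H_k/d\to1$. Proposition 8, applied to $\Sigma_k$ and $\partial\Omega_{V_k}\setminus\partial M$, gives a contradiction. ∎

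## 7. Sharpness: proof of Theorem 4

Choose $\psi\in C_c^\infty(-1,1)$ with $0\le\psi\le1$, $\psi(0)=1$ and $\int\psi=1$. Put $\ell_j=6/(n\pi^2j^2)$, so that $\ell_j<\frac12$ and $\sum_{j\ge1}\ell_j=1/n$. Let $m=\frac12$. Define a function $\mu(s)$, vanishing near $s=0$, by
$$s\mu'(s)=nm\sum_{j\ge1}\psi\Big(\frac{\log s-j}{\ell_j}\Big).$$
Then $\mu=0$ on $[0,e^{1/2}]$, $\mu<m$ everywhere, and $\mu\to m$ at infinity. On $\mathbb R^n$, with $s=|x|$, let
$$g=f^{-1}ds^2+s^2g_{\mathbb S^d},\qquad f=1-2\mu(s)s^{2-n}>0 .$$

For every $i$ we have $|\partial^i\sigma|\le C_is^{2-n-i}(\log s)^{2i}$ at infinity. The mass is $m$. The scalar curvature is $R=2d\,\mu'(s)\,s^{1-n}$. It is integrable, and $0\le s^nR\le2n(n-1)m$.

The centered spheres have mean curvature $H=d\sqrt f/s>0$. By the maximum principle there are no closed minimal hypersurfaces. On these spheres,
$$|h_g|^2+\operatorname{Ric}(\nu_g,\nu_g)=-\sqrt f\,\partial_sH=\frac d{s^2}+\frac d{s^n}\big(s\mu'-n\mu\big).$$
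At $s=e^j$ we have $s\mu'=nm>n\mu$. The first nonzero eigenvalue of the Laplacian on the sphere is $d/s^2$. So the centered sphere of radius $e^j$ is unstable.

Let $V_j$ be the volume it encloses. By Theorem 2, for large $j$ there is an isoperimetric region of volume $V_j$ bounded by a single sphere. That sphere is stable, so it is not the centered one, and hence it is not $SO(n)$-invariant. Since $SO(n)$ is connected, its orbit is infinite. Every member of the orbit bounds an isoperimetric region of volume $V_j$. ∎
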